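# The maximal growth factor of Gaussian elimination with complete and rook pivoting

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the largest growth factor of an $n\times n$ matrix under Gaussian elimination is $n^{\frac18\log_2 n+O(\log\log n)}$ with complete pivoting and $n^{\frac14\log_2 n+O(1)}$ with rook pivoting. The leading constants were previously known only to lie in $[1/16,\,0.145]$ and $[1/4,\,0.520]$. We also determine the asymptotics for the threshold versions of both rules. The upper bounds adapt the determinant method that DeVore, Petrova and Wojtaszczyk used to analyse greedy reduced bases.

## 1. Introduction

Throughout, $\log=\log_2$ and $\|A\|_{\max}=\max_{i,j}|A_{ij}|$. All implied constants are absolute.

One step of Gaussian elimination is the map
$$
\begin{pmatrix} d& y^T\\ x& Z\end{pmatrix}\longmapsto Z-d^{-1}xy^T ,
$$
and $d$ is its *pivot*. We call $A$ and its successive images the *active matrices* of $A$. The *growth factor* is
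$$
\rho(A)=\max\{\|S\|_{\max}: S\text{ an active matrix of }A\}\,/\,\|A\|_{\max}.
$$
It governs the rounding error analysis of the algorithm [W].

Row and column interchanges can be made in advance, so it suffices to study matrices that need none. Let $0<\gamma\le1$. A square matrix with nonzero pivots is

- *$\gamma$-completely pivoted* if every pivot has modulus at least $\gamma$ times that of every entry of its active matrix;
- *$\gamma$-rook pivoted* if this is required only for the entries in the row and column of the pivot.

Let $g^{\rm CP}(n,\gamma)$ and $g^{\rm RP}(n,\gamma)$ be the suprema of $\rho$ over the $n\times n$ matrices of these classes. The case $\gamma=1$ is ordinary complete or rook pivoting, and then we omit $\gamma$. Our upper bounds are proved for complex matrices and our examples are real, so the results hold over both fields.

### Previous results

Estimating $g^{\rm CP}(n)$ is one of the oldest problems in numerical analysis. Wilkinson [W] proved $g^{\rm CP}(n)\le 2n^{\frac14\ln n+\frac12}$ in 1961. The conjecture that $g^{\rm CP}(n)\le n$ for real matrices was refuted by Gould [G] and Edelman [E]; see also [EU]. The first improvement of Wilkinson's bound, and the best so far, is the bound $n^{0.2079\ln n+0.91}$ of Bisain, Edelman and Urschel [BEU]. For rook pivoting the best upper bound is Foster's $\frac32n^{\frac34\ln n}$ [F].

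In 2026 Shah and Urschel [SU] proved the first superpolynomial lower bounds:
$$
g^{\rm CP}(n)\ge n^{(\frac1{16}-o(1))\log n},\qquad g^{\rm RP}(n)\ge n^{(\frac14-o(1))\log n}.
$$
Thus both quantities are $n^{\Theta(\log n)}$, but the constants in the exponents remained unknown. The table lists the constant $c$ in bounds of the form $n^{(c+o(1))\log_2 n}$.

| Rule | Best lower bound | Best upper bound | This paper |
|---|---|---|---|
| complete | $1/16$ [SU] | $\approx0.144$ [BEU] | $c=1/8$ |
| rook | $1/4$ [SU] | $\approx0.520$ [F] | $c=1/4$ |

### New results

Put $\lambda=\log(1/\gamma)$.

**Theorem 1.** For $n\ge4$,
$$
\Big|\log g^{\rm CP}(n)-\tfrac18\log^2n\Big|\le \tfrac12\log n\,\log\log n+O(\log n).
$$
More generally, uniformly in $0<\gamma\le1$,
$$
\log g^{\rm CP}(n,\gamma)=\tfrac18\log^2n+\tfrac12\lambda\log n+O\big((\log n+\lambda)\log\log n\big).
$$

**Theorem 2.** For $n\ge2$, uniformly in $0<\gamma\le1$,
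$$
\log g^{\rm RP}(n,\gamma)=\tfrac14\log^2n+\lambda\log n+O(\log n+\lambda).
$$

In Theorem 1 both the upper and the lower bound have a new leading constant. In Theorem 2 the main new statement is the upper bound. The lower bound there recovers the constant of [SU] by an explicit construction that is optimal up to a polynomial factor. Together the theorems give
$$
g^{\rm RP}(n)=g^{\rm CP}(n)^{2+o(1)}.
$$

### Method and credit

DeVore, Petrova and Wojtaszczyk [DPW, Lemma 2.1 and Theorem 3.2] analyse a weak greedy algorithm as follows. A block of greedy steps produces a triangular matrix whose determinant is the product of the greedy errors. The rows of this matrix are close to a low-dimensional space, so the determinant is small.

Pivoting with threshold $\gamma$ is also a weak greedy algorithm, and the pivots play the role of the greedy errors. No approximating spaces are given in advance, but the elimination supplies them: each active matrix differs by rank at most $\ell$ from a submatrix of the active matrix $\ell$ steps earlier. This observation appears in [BEU], where it is combined with a two-block determinant inequality similar to that of [DPW], for one $\ell$ at a time. We use all ranks $\ell$ in a single inequality, and this turns out to be sharp. For rook pivoting we apply the same principle to the triangular submatrices that carry the largest pivots.

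Our lower bounds follow the general plan of [SU]: enlarge a matrix repeatedly, using a leading block whose pivots are large enough to be selected first. The main new ingredient is Lemma 5, which creates $n$ pivots of size $n^{1/4}$ from bounded entries using only $o(n)$ extra rows and columns.

We use only textbook facts: the Eckart–Young theorem, the Cauchy–Binet formula, and the inequalities of Hadamard and Hoeffding.

### Two elementary observations

**(a)** If $A$ is $\gamma$-pivoted in either sense and $c\ge\gamma\|A\|_{\max}$, then so is $cI\oplus A$. Taking $c=\|A\|_{\max}$ shows that $g^{\rm CP}$ and $g^{\rm RP}$ are nondecreasing in $n$.

**(b)** Consider $\begin{pmatrix}pI_n&Y\\-X&0\end{pmatrix}$, where $X$ has columns $x_s$ and $Y$ has rows $y_s^T$. After $t\le n$ elimination steps, the lower right block equals $p^{-1}\sum_{s\le t}x_sy_s^T$. All other surviving entries are unchanged.

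## 2. Complete pivoting: the upper bound

The following is a version of [DPW, Lemma 2.1] that uses approximations of every rank.

**Lemma 3.** Let $G\in\mathbb C^{k\times k}$. Suppose that for each $0\le\ell<k$ there is a matrix of rank at most $\ell$ within Frobenius distance $\varepsilon_\ell$ of $G$. Then for every integer $1\le h\le k$,
$$
|\det G|\le h^{-k/2}\,\varepsilon_0^{\,h}\prod_{\ell=1}^{k-h}\varepsilon_\ell .
$$

*Proof.* Let $\sigma_1\ge\dots\ge\sigma_k$ be the singular values of $G$. By Eckart–Young, $\sum_{j>\ell}\sigma_j^2\le\varepsilon_\ell^2$. Hence $h\sigma_{\ell+h}^2\le\varepsilon_\ell^2$ for $1\le \ell\le k-h$. The arithmetic–geometric mean inequality gives $\prod_{j\le h}\sigma_j^2\le(\varepsilon_0^2/h)^h$. Multiply these inequalities. ∎

Let $A$ be $\gamma$-completely pivoted of order $n\ge4$, with pivots $d_1,\dots,d_n$. Choose $t$ with $|d_t|$ maximal. Then
$$
\rho(A)\le\gamma^{-1}|d_t|/|d_1|.
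$$
The leading $t\times t$ submatrix $A_t$ is $\gamma$-completely pivoted with pivots $d_1,\dots,d_t$. Put $J=\lceil\log n\rceil$ and form $\tilde A=|d_1|I\oplus A_t$ of order $2^{J+2}$. By (a), it is $\gamma$-completely pivoted.

Let $G_k$ be the $k\times k$ active matrix of $\tilde A$, and let $p_k$ be the modulus of its pivot. Then $p_1=|d_t|$ is the largest of the $p_k$, and $p_k=|d_1|$ for $k\ge t$. Define
$$
f_k=\log(p_1/p_k)\ge0,\qquad F(k)=f_1+\dots+f_k .
$$
We have
$$
\log\rho(A)\le\lambda+f_k\qquad(k\ge n). \tag{1}
$$

### The determinant inequality

Let $k\le2^{J+1}$ and $0\le\ell<k$. The matrix $G_k$ is the trailing $k\times k$ block of $G_{k+\ell}$ minus $\ell$ matrices of rank at most one. That block has entries of modulus at most $p_{k+\ell}/\gamma$. Lemma 3 therefore applies with $\varepsilon_\ell=kp_{k+\ell}/\gamma$, and gives
$$
p_1\cdots p_k=|\det G_k|\le\Big(\frac{k}{\gamma\sqrt h}\Big)^k p_k^{\,h}\prod_{i=k+1}^{2k-h}p_i .
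$$
Divide by $p_1^k$ and take logarithms:
$$
F(2k-h)+hf_k\le2F(k)+k\Big(\log\frac k{\sqrt h}+\lambda\Big)\qquad(1\le h\le k). \tag{2}
$$

### Iteration

For $j\ge1$ put
$$
k_j=\lceil2^j(1+1/j)\rceil,\qquad h_j=2k_j-k_{j+1}.
$$
Then $2^j\le k_j\le2^{j+1}\le k_{j+1}$, so $h_j\le k_j$. Also
$$
h_j+1>\frac{2^{j+1}}{j(j+1)}>1 .
$$
Since $h_j$ is an integer, $h_j\ge1$, and so $h_j\ge (h_j+1)/2\ge 2^j/(j(j+1))$. It follows that $k_j^2/h_j\le2^{j+3}j^2$. Moreover $k_j/2^j\le1+2/j$.

Apply (2) with $k=k_j$ and $h=h_j$, and discard the nonnegative term $hf_k$. For $1\le j<J$ we get
$$
\frac{F(k_{j+1})}{2^{j+1}}\le\frac{F(k_j)}{2^j}+\Big(\frac12+\frac1j\Big)\Big(\frac j2+\log j+\frac32+\lambda\Big).
$$
A single elimination step gives $p_{k-1}\le(\gamma^{-1}+\gamma^{-2})p_k$. Hence $f_k-f_{k-1}\le1+2\lambda$ and $F(k_1)=F(4)\le6(1+2\lambda)$. Summing over $j$,
$$
\frac{F(k_J)}{2^J}\le\frac{J^2}8+\frac12J\log J+\frac{\lambda J}2+O(J+\lambda\log J).
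$$

Finally, (2) with $h=k$ reads $f_k\le F(k)/k+\frac12\log k+\lambda$. Use this with $k=k_J\ge 2^J\ge n$ in (1). We obtain
$$
\log g^{\rm CP}(n,\gamma)\le\tfrac18\log^2n+\tfrac12\lambda\log n+\tfrac12\log n\log\log n+O(\log n+\lambda\log\log n). \tag{3}
$$

## 3. Complete pivoting: the lower bound

We show that slightly more than doubling the order $n$ multiplies the growth by nearly $n^{1/4}\gamma^{-1/2}$. We use Hoeffding's inequality in the following form. If $\xi_l$ are independent uniform signs and $a_l$ are real numbers with $\sum a_l^2\le1$, then
$$
\mathbb P\Big(\Big|\sum_l\xi_la_l\Big|>K\Big)\le2e^{-K^2/2}.
$$

### A factorization with small partial sums

**Lemma 4.** Let $B\in\mathbb R^{n\times n}$ satisfy $\|B\|_{\max}\le1$, and put $K=\sqrt{2\ln(5n^3)}$. There are $X,Y\in\mathbb R^{n\times n}$, with columns $x_s$ and rows $y_s^T$ respectively, such that
$$
\|X\|_{\max},\|Y\|_{\max}\le1,\qquad XY=\frac{\sqrt{n/2}}K\,B,\qquad
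\Big\|\sum_{s\le t}x_sy_s^T\Big\|_{\max}\le\sqrt{n/2}\quad(1\le t\le n).
$$

*Proof.* The Hartley matrix
$$
H_{ab}=n^{-1/2}\Big(\cos\frac{2\pi ab}n+\sin\frac{2\pi ab}n\Big)
$$
is orthogonal, and $\|H\|_{\max}\le\sqrt{2/n}$. Let $\Pi_t$ be the orthogonal projection onto the span of its first $t$ columns. Let $E=\operatorname{diag}(\xi_1,\dots,\xi_n)$ have independent uniform signs, and set
$$
X=\sqrt{n/2}\,EH,\qquad Y=K^{-1}H^TEB .
$$
Then $\|X\|_{\max}\le1$, and
$$
\sum_{s\le t}x_sy_s^T=\frac{\sqrt{n/2}}{K}\,E\,\Pi_tEB .
$$
For $t=n$ this is the required formula for $XY$.

It remains to choose $E$ so that all entries of $H^TEB$ and of $\Pi_1EB,\dots,\Pi_nEB$ have modulus at most $K$. The rows of $H^T$ and of each $\Pi_t$ have Euclidean norm at most one. So each of these at most $2n^3$ entries has the form $\sum_l\xi_la_l$ with $\sum a_l^2\le1$. The probability that one of them exceeds $K$ in modulus is at most $4n^3e^{-K^2/2}=4/5$. ∎

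### Creating many large pivots in few steps

**Lemma 5.** Let $p>2$. Let $M\in\mathbb R^{m\times m}$ have some diagonal entries equal to $p$, and all its other entries of modulus at most $1$. Suppose the positive integer $r$ satisfies
$$
r>2p^2\ln\big(2(m+r)^3\big).
$$
Then there is a real matrix $A$ of order $m+r$ with $\|A\|_{\max}=2$ whose first $r$ elimination steps obey the complete pivoting rule (with $\gamma=1$) and produce $M$.

*Proof.* We arrange that all future pivots grow at the same rate, while the updates to the off-diagonal entries largely cancel.

Index the rows and columns of $M$ by $r+1,\dots,r+m$. Let $\mathcal T$ consist of $1,\dots,r$ and the indices $i$ with $M_{ii}=p$. Put
$$
\delta=\frac{p-2}r,\qquad c_s=2+(s-1)\delta,\qquad \eta_s=\sqrt{\delta c_s}\qquad(1\le s\le r+1).
$$
Then $c_{r+1}=p$ and $\eta_s\le p/\sqrt r\le1$.

For $1\le s\le r$, let $u_s$ be a random vector indexed by $s+1,\dots,r+m$. Its coordinates in $\mathcal T$ are uniform signs and its other coordinates are zero. All the signs are independent. Define matrices $S_s$, indexed by $s,\dots,r+m$, by the backward recursion
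$$
S_{r+1}=M,\qquad
S_s=\begin{pmatrix}c_s&\eta_su_s^T\\-\eta_su_s&S_{s+1}-\delta u_su_s^T\end{pmatrix}.
$$
Since $\eta_s^2/c_s=\delta$, one elimination step maps $S_s$ to $S_{s+1}$.

*Diagonal entries.* By backward induction, $S_s(i,i)=c_s$ for all $i\in\mathcal T$ with $i\ge s$. For $i\notin\mathcal T$ we have $|S_s(i,i)|=|M_{ii}|\le1$.

*Off-diagonal entries.* Let $i\ne j$ with $i,j\ge s$, and put $v=\min(i,j,r+1)$. Then
$$
S_s(i,j)=S_v(i,j)-\delta\sum_{t=s}^{v-1}u_t(i)u_t(j).
$$
The entry $S_v(i,j)$ is $0$, $\pm\eta_v$, or an off-diagonal entry of $M$, so its modulus is at most $1$. The sum is either zero or a sum of at most $r$ independent uniform signs. Since $\delta\sqrt r\le p/\sqrt r$, Hoeffding's inequality gives
$$
\mathbb P\big(|S_s(i,j)|>2\big)\le2e^{-r/(2p^2)}<(m+r)^{-3}.
$$

There are at most $(m+r)^3$ triples $(s,i,j)$. So for some choice of signs, all off-diagonal entries of all the $S_s$ have modulus at most $2$. As $c_s\ge2$, each pivot is then an entry of largest modulus. Take $A=S_1$. ∎

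### The recursion

**Proposition 6.** There is an absolute constant $n_0$ such that for all $n\ge n_0$ and $0<\gamma\le1$,
$$
g^{\rm CP}\big(2n+\lceil n^{2/3}\rceil,\gamma\big)\ge\frac{(n/2)^{1/4}}{2\sqrt{2\gamma\ln(5n^3)}}\;g^{\rm CP}(n,\gamma),
$$
where both suprema are over real matrices.

*Proof.* Let $B$ be real and $\gamma$-completely pivoted of order $n\ge2$, with $\|B\|_{\max}=1$. Take $X,Y,K$ from Lemma 4, and put
$$
p=\sqrt\gamma\,(n/2)^{1/4},\qquad M=\begin{pmatrix}pI_n&Y\\-X&0\end{pmatrix}.
$$
By (b), the first $n$ pivots of $M$ equal $p$. During these steps, the entries of the lower right block have modulus at most $\sqrt{n/2}/p=p/\gamma$. The entries of $X$ and $Y$ have modulus at most $1\le p/\gamma$. So these steps obey the $\gamma$-complete pivoting rule. They produce
$$
p^{-1}XY=\mu B,\qquad\mu=\frac{(n/2)^{1/4}}{K\sqrt\gamma}.
$$
Hence $M$ is $\gamma$-completely pivoted.

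Let $r=\lceil n^{2/3}\rceil$. If $p\le2$, put $A=2I_r\oplus M$. If $p>2$, take $A$ from Lemma 5 with $m=2n$. Its hypothesis holds for all $n$ above an absolute constant, because $p^2\le\sqrt n$.

In both cases $A$ is $\gamma$-completely pivoted of order $2n+r$, has $\|A\|_{\max}=2$, and has $\mu B$ as an active matrix. Thus $\rho(A)\ge\frac\mu2\rho(B)$. ∎

*Proof of Theorem 1.* Starting from the integer $n_0\ge4$, define $n_{j+1}=2n_j+\lceil n_j^{2/3}\rceil$. Then $n_j\ge2^j$ and
$$
\frac{n_{j+1}}{2^{j+1}}\le\frac{n_j}{2^j}\big(1+2^{-j/3}\big),
$$
so $n_j=O(2^j)$. For $n\ge n_0$, let $J$ be maximal with $n_J\le n$. Then $J=\log n-O(1)$. Monotonicity and Proposition 6 give
$$
\begin{aligned}
\log g^{\rm CP}(n,\gamma)&\ge\sum_{j=0}^{J-1}\Big(\frac j4+\frac\lambda2-\frac12\log\log n-O(1)\Big)\\
&\ge\tfrac18\log^2n+\tfrac12\lambda\log n-\tfrac12\log n\log\log n-O(\log n+\lambda).
\end{aligned}
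$$
For $4\le n<n_0$ the final bound holds because $g^{\rm CP}\ge1$. Together with (3), this proves Theorem 1. ∎

**Remark.** For $\gamma=1$ the result does not depend on how ties are broken. Replace $A_{ij}$ by $\theta^{i+j}A_{ij}$ with $0<\theta<1$. All active matrices are rescaled in the same way, so each pivot becomes the unique entry of largest modulus. The growth factor tends to $\rho(A)$ as $\theta\to1$.

## 4. Rook pivoting: the upper bound

Let $A$ be $\gamma$-rook pivoted of order $n$, with $\|A\|_{\max}=1$. Write $A=LDU$, where $L$ is unit lower triangular, $U$ is unit upper triangular, and $D=\operatorname{diag}(d_1,\dots,d_n)$ contains the pivots. The rook condition says that $\|L\|_{\max},\|U\|_{\max}\le1/\gamma$.

Every entry of an active matrix has the form $\sum_{j\ge t}L_{aj}d_jU_{jb}$. Therefore
$$
\rho(A)\le n\gamma^{-2}\max_i|d_i|. \tag{4}
$$

A rook pivot does not control the whole active matrix, so we group the pivots by size instead of by time. For $s\ge1$ define
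$$
\Psi(s)=n\ln(1+1/s)+\sum_{i=1}^n\ln\big(1+|d_i|/s\big).
$$

**Lemma 7.** For every $\mathcal I\subseteq\{1,\dots,n\}$ of cardinality $k$ and every $s\ge1$,
$$
2\sum_{i\in\mathcal I}\ln\frac{|d_i|}s\le k\ln\frac k{\gamma^2}+\Psi(s).
$$
For $k=0$ the first term on the right is read as $0$.

*Proof.* Assume $k\ge1$. The principal submatrices $L_{\mathcal{II}}$ and $U_{\mathcal{II}}$ are unit triangular. So $G=L_{\mathcal{II}}D_{\mathcal{II}}U_{\mathcal{II}}$ has determinant $\prod_{i\in\mathcal I}d_i$. On the other hand,
$$
G=A_{\mathcal{II}}-\sum_{j\notin\mathcal I}d_j\,L_{\mathcal Ij}U_{j\mathcal I}.
$$
Splitting $A_{\mathcal{II}}$ into its $k$ rows, we can write $G=\sum_{j=1}^nc_j\,x_jy_j^T$. Here $c_j=1$ for $j\in\mathcal I$ and $c_j=-d_j$ otherwise, and all $x_j,y_j\in\mathbb C^k$ have Euclidean norm at most $\sqrt k/\gamma$.

The Cauchy–Binet formula and Hadamard's inequality give
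$$
|\det G|\le\Big(\frac k{\gamma^2}\Big)^k\sum_{|\mathcal J|=k}\prod_{j\in\mathcal J}|c_j|
\le\Big(\frac k{\gamma^2}\Big)^ks^k\prod_{j=1}^n\Big(1+\frac{|c_j|}s\Big).
$$
Hence
$$
\prod_{i\in\mathcal I}\frac{|d_i|}s\le\Big(\frac k{\gamma^2}\Big)^k\Big(1+\frac1s\Big)^n\prod_{j\notin\mathcal I}\Big(1+\frac{|d_j|}s\Big).
$$
Multiply by the inequality $\prod_{i\in\mathcal I}|d_i|/s\le\prod_{i\in\mathcal I}(1+|d_i|/s)$ and take logarithms. ∎

The next lemma shows that a suitable increase of $s$ nearly halves $\Psi$. Put
$$
w_*=20+\ln(1/\gamma),\qquad\kappa(w)=e^{2(w-w_*)}.
$$

**Lemma 8.** Suppose that $s\ge1$, $w\ge w_*$ and $\Psi(s)\le w\kappa(w)$. Then
$$
\Psi(e^ws)\le w'\kappa(w'),\qquad\text{where } w'=w-\frac{\ln2}2+\frac2w .
$$

*Proof.* Put $\tau=e^w$, $\mathcal I=\{i:|d_i|>\tau s\}$ and $k=|\mathcal I|$. Each $i\in\mathcal I$ contributes at least $w$ to $\Psi(s)$. Thus $k\le\kappa(w)\le\gamma^2\tau^2$, and Lemma 7 gives
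$$
\sum_{i\in\mathcal I}\ln\frac{|d_i|}{\tau s}\le\frac12\Psi(s). \tag{5}
$$

For every $y>0$,
$$
\ln(1+y/\tau)\le\max\{0,\ln(y/\tau)\}+\frac{\ln(1+y)}{\ln(1+\tau)}. \tag{6}
$$
Indeed, if $y\le\tau$, the left side is at most $y/\tau$, which is at most the last term by concavity of $\ln(1+y)$. If $y>\tau$, the left side is at most $\ln(y/\tau)+\ln2$, and the last term exceeds $1$.

Apply (6) to each of the $2n$ terms of $\Psi(\tau s)$, with $y=1/s$ or $y=|d_i|/s$. Only the indices in $\mathcal I$ have $y>\tau$. By (5),
$$
\Psi(\tau s)\le\Big(\frac12+\frac1w\Big)\Psi(s)\le\frac{\kappa(w)}2(w+2).
$$
On the other hand, since $w\ge20$,
$$
w'\kappa(w')=\frac{\kappa(w)}2e^{4/w}w'\ge\frac{\kappa(w)}2\Big(1+\frac4w\Big)(w-1)\ge\frac{\kappa(w)}2(w+2).
$$
This proves the lemma. ∎

*Proof of the upper bound in Theorem 2.* Apply Lemma 7 with $s=1$ and $\mathcal I=\{i:|d_i|>1\}$. It gives
$$
\Psi(1)\le2n\ln2+\sum_{i\in\mathcal I}\ln|d_i|\le2n\ln2+\frac n2\ln\frac n{\gamma^2}+\frac12\Psi(1).
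$$
Thus $\Psi(1)\le2n\ln(4\sqrt n/\gamma)$. With $s_0=1$ and $w_0=w_*+\frac12\ln(2n)$, we have $\kappa(w_0)=2n$ and so $\Psi(s_0)\le w_0\kappa(w_0)$.

As long as $w_j\ge w_*$, define
$$
s_{j+1}=e^{w_j}s_j,\qquad w_{j+1}=w_j-\Delta_j,\qquad\Delta_j=\frac{\ln2}2-\frac2{w_j}\in\Big[\frac15,1\Big].
$$
Let $J$ be the first index with $w_J<w_*$. Then $J=O(\log n)$ and $w_J\ge w_*-1$. By Lemma 8, $\Psi(s_J)\le w_J\kappa(w_J)\le w_*$. Consequently
$$
\max_i|d_i|\le e^{w_*}s_J. \tag{7}
$$

To estimate $\ln s_J=\sum_{j<J}w_j$, note that
$$
w_j^2-w_{j+1}^2=2w_j\Delta_j-\Delta_j^2\ge w_j\ln2-5.
$$
Summing over $j<J$ gives
$$
\ln2\cdot\ln s_J\le w_0^2-(w_*-1)^2+5J\le\tfrac14\ln^2(2n)+w_*\ln(2n)+2w_*+5J.
$$
Dividing by $\ln^22$, we obtain
$$
\log s_J\le\tfrac14\log^2n+\lambda\log n+O(\log n+\lambda).
$$
By (4) and (7), the same bound holds for $\log\rho(A)$. ∎

## 5. Rook pivoting: an explicit lower bound

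Let
$$
C=\begin{pmatrix}0&1&1&1\\-1&0&1&-1\\-1&-1&0&1\\-1&1&-1&0\end{pmatrix},\qquad T=\tfrac12(I+C).
$$
Since $C^T=-C$ and $C^2=-3I$, the matrix $T$ is orthogonal and $T^2=\frac12(C-I)$. So all entries of $T^{\pm1}$ and $T^{\pm2}$ equal $\pm\frac12$.

For $j\ge0$, put $m_j=\lfloor j/2\rfloor$. Let $T_j=T$ for even $j$ and $T_j=T^{-1}$ for odd $j$. Define the orthogonal matrix
$$
Q_j=I_{2^{j-2m_j}}\otimes T_j^{\otimes m_j}
$$
of order $2^j$. Define $B_j$, also of order $2^j$, by
$$
B_0=(1),\qquad B_{j+1}=\begin{pmatrix}\gamma I&\frac12Q_j^TB_j\\-2^{m_j}Q_j&0\end{pmatrix}.
$$

**Lemma 9.** $\|B_j\|_{\max}\le1$ for all $j$.

*Proof.* The entries in the left half of $B_{j+1}$ have modulus at most $1$. Each column in the right half comes from a column $v$ of $B_j$ by the map
$$
v\longmapsto\tfrac12\begin{pmatrix}1\\0\end{pmatrix}\otimes Q_j^Tv . \tag{8}
$$
This map halves Euclidean norms, which settles the descendants of the column of $B_0$.

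Every other column descends from a column in the left half of some $B_{i+1}$. With $m=m_i$, that column has the form
$$
z+2^m\,y\otimes R^{\otimes m}e,\qquad\|z\|_2\le1,\quad\|y\|_2\le1, \tag{9}
$$
where $R=T_i$ and $e$ is a standard basis vector of $\mathbb R^{4^m}$. Here $z$ is the contribution of the block $\gamma I$.

For $j>i$ we have $m_j\ge m$, so $Q_j^T=Q'\otimes(T_j^{-1})^{\otimes m}$ with $Q'$ orthogonal. Hence (8) preserves the form (9), halves the norms of $z$ and $y$, and replaces $R$ by $T_j^{-1}R$.

For $j=i+1,i+2,\dots$, the matrices $T_j^{-1}$ are alternately $T_i$ and $T_i^{-1}$. Thus $R$ is always $T_i$ or $T_i^2$, and all entries of $2^mR^{\otimes m}e$ are $\pm1$. After one or more applications of (8), the entries of the column therefore have modulus at most $\frac12+\frac12$. ∎

*Proof of the lower bound in Theorem 2.* By (b) and Lemma 9, the first $2^j$ elimination steps on $B_{j+1}$ obey the $\gamma$-rook rule. They produce $2^{m_j-1}\gamma^{-1}B_j$.

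By induction, $B_J$ is $\gamma$-rook pivoted and its last pivot is $\prod_{j<J}(2^{m_j-1}\gamma^{-1})$. Hence
$$
\log\rho(B_J)\ge\sum_{j=0}^{J-1}(m_j-1+\lambda)\ge\frac{J^2}4-2J+\lambda J .
$$
Take $J=\lfloor\log n\rfloor$ and use monotonicity in $n$. This completes the proof of Theorem 2. ∎

## 6. What remains open

Theorem 2 determines $g^{\rm RP}(n)$ up to a polynomial factor. Theorem 1 determines $g^{\rm CP}(n)$ up to a factor $n^{O(\log\log n)}$, and we do not know whether $g^{\rm CP}(n)=n^{\frac18\log n+O(1)}$. The results are asymptotic, and we have not optimized the constants for small $n$.
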